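\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newenvironment{items}{\begin{list}{}
{\labelwidth24pt \leftmargin30pt \topsep3pt \itemsep1pt \parsep0pt}}
{\end{list}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ra}{\rightarrow}
\newcommand{\ol}{\overline}

\begin{document}

\title{The cohomology rings of congruence quotients \\
and of finite $p$-groups of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The congruence quotients of a compact $p$-adic analytic group form an
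infinite family of finite groups. We prove that almost all of them have the
same mod-$p$ cohomology ring, and we identify this ring. For
$\GL_n(\Z/p^k)$ the ring is independent of $k$ once $k \geq 4\log_p n + 4$,
and already for $k \geq 2$ if $p > 2n^2$. We also show that the cohomology
ring of an arbitrary finite $p$-group is determined by a quotient whose order
is bounded in terms of $p$ and the rank, together with a module and a
cohomology class of degree three.
\end{abstract}

\section{Introduction}

A finite $p$-group has rank at most $r$ if each of its subgroups can be
generated by $r$ elements. The $p$-groups of a given coclass have bounded
rank, and so do the finite quotients of a $p$-adic analytic pro-$p$-group.
Carlson \cite{Car} showed that only finitely many mod-$2$ cohomology rings
occur among the $2$-groups of a given coclass. Symonds \cite{Sym} extended
this to all primes, and from bounded coclass to bounded rank. These
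finiteness theorems do not say which groups share a ring, or what the ring is.

Eick and Green \cite{EG} took up the first question for the coclass families
of \cite{ELG}. They proved that the Quillen category is eventually constant
along such a family, and they conjectured the same for the cohomology ring.
A coclass family comes from a pro-$p$-group with an open abelian subgroup.
Here we treat both questions for arbitrary compact $p$-adic analytic groups
and for arbitrary $p$-groups of bounded rank. We write $H^*(G)$ for
$H^*(G,\F_p)$. The basic example is the following.

\begin{theorem} \label{thm:gl}
Let $p$ be a prime, let $n \geq 1$, and let $c$ be the least integer with
$p^c > 2n^2$. Then the rings $H^*(\GL_n(\Z/p^k))$ with $k \geq 2c$ are all
isomorphic as graded algebras over $H^*(\GL_n(\F_p))$. If $p > 2n^2$, then
for every $k \geq 2$ there is an isomorphism of graded rings
\[ H^*(\GL_n(\Z/p^k)) \;\cong\; \bigoplus_{a=0}^{n^2} \; \bigoplus_{b \geq 0}
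   H^a(\GL_n(\Z_p), S^b). \]
Here $S^b$ is the space of homogeneous polynomials of degree $b$ on the
$n \times n$ matrices over $\F_p$, with the conjugation action, and the
summand $H^a(\GL_n(\Z_p), S^b)$ has degree $a+2b$.
\end{theorem}

The bound $2c$ is at most $4\log_p n + 4$. In Section \ref{example} we show
for odd $p$ that it cannot be replaced by $\log_p(n+2)$, so its order of
growth is correct for isomorphisms over $H^*(\GL_n(\F_p))$.

Theorem \ref{thm:gl} is a special case of our main result, which is proved in
Section \ref{congruence}. It concerns a profinite group $\Gamma$ with a
{\em congruence filtration} $\Gamma_1 \geq \Gamma_2 \geq \ldots$ and its Lie
lattice $\g$; the definition is in Section \ref{filtrations}. Every infinite
compact $p$-adic analytic group has such a filtration: take
$\Gamma_k = U^{p^{k-1}}$ for any open normal uniform subgroup $U$.

\begin{theorem} \label{thm:main}
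Let $(\Gamma_k \mid k \geq 1)$ be a congruence filtration of $\Gamma$ whose
lattice $\g$ has rank $d$. Let $p^c > 2d$ and $k \geq 2c$.
\begin{items}
\item[\rm (a)]
There is an isomorphism of graded algebras over $H^*(\Gamma/\Gamma_c)$
\[ H^*(\Gamma/\Gamma_k) \;\cong\;
   H^*\big((\g \otimes \Q_p/\Z_p) \rtimes \Gamma\big), \]
where the right hand side is continuous cohomology. If $p^c > pd$, then this
isomorphism commutes with the Steenrod operations.
\item[\rm (b)]
If $d < 2p-2$ and $\Gamma$ has no element of order $p$, then
$H^*(\Gamma/\Gamma_k) \cong H^*(\Gamma, S)$ as graded rings. Here $S$ is the
symmetric algebra on $(\g/p\g)^*$, with generators in degree two.
\end{items}
\end{theorem}

Note that the bound on $k$ does not involve the finite group
$\Gamma/\Gamma_1$. The Quillen category of a finite group can be recovered,
up to equivalence, from the cohomology ring with its Steenrod operations
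\cite{Rec}. So we obtain a non-abelian counterpart of the main theorem of
\cite{EG}.

\begin{corollary}
If $p^c > pd$, then the groups $\Gamma/\Gamma_k$ with $k \geq 2c$ have
equivalent Quillen categories at the prime $p$.
\end{corollary}

The method also applies to finite $p$-groups which do not come from any given
infinite group. The next theorem is proved in Section \ref{rank}.

\begin{theorem} \label{thm:rank}
Let $r \geq 1$ and $\ell = \lceil \log_2 r \rceil + 2$, and let $q$ be the
least power of $p$ with $q > pr$.
\begin{items}
\item[\rm (a)]
To each finite $p$-group $G$ of rank at most $r$ one can assign a
characteristic subgroup $N$ with $|G:N^q| \leq p^{6\ell r(r+1)}$, in which
$A = \{x \in N \mid x^q = 1\}$ is a central subgroup, and a class
$\eta \in H^3(G/N, A)$, so that the following holds. If two groups have
isomorphic data $(G/N^q, N/N^q, A, \eta)$, where $A$ is regarded as a
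$G/N$-module, then their cohomology rings are isomorphic over the Steenrod
algebra.
\item[\rm (b)]
The number of isomorphism types of cohomology rings of $p$-groups of rank at
most $r$ lies between $p^{\frac{2}{27}r^3 - O(r^2)}$ and $p^{9\ell^4 r^4}$.
This holds with or without the Steenrod operations.
\end{items}
\end{theorem}

Thus the logarithm of the number of rings in Symonds' theorem grows
polynomially with the rank. Our proof is independent of his, and it needs no
bound on the degrees of generators.

All three theorems come from one comparison theorem, proved in Section
\ref{compare}. The groups above have a normal subgroup $N$ of bounded index
with the same cohomology ring as $K(\Z^d,1) \times K(\Z^d,2)$. When $N$ is not
abelian there is in general no map to this space that induces the
isomorphism. There is only a map to $K(B,1) \times K(A,2)$, where $A$ and $B$
are isomorphic to $(\Z/q)^d$, and this space has far too much cohomology. We
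cut its cochain complex down by imposing bounds on polynomial degree. The
resulting subcomplex has the correct cohomology in all degrees as soon as
$q > 2d$, and it is invariant under automorphisms and translations. So it can
be twisted by the finite quotient $G/N$.

We know of the following related work. Meyer \cite{Mey} studies
$\GL_2(\Z/p^k)$ and $\mathrm{SL}_2(\Z/p^k)$ for odd $p$, and shows that the
$E_2$-page of a suitable spectral sequence is independent of $k \geq 2$.
D\'iaz Ramos, Garaialde Oca\~na and Gonz\'alez-S\'anchez \cite{DGG} compare
the cochain complexes of abelian $p$-groups of rank less than $p$
equivariantly. Hahn, Levy and Senger \cite{HLS} prove a stabilisation in $k$
for the algebraic $K$-theory of $\Z/p^k$ modulo $p$ and a power of $v_1$,
which may be seen as a stable analogue of Theorem \ref{thm:gl}. Polynomial
cochains go back to Lazard \cite{Laz}, and Ekedahl \cite{Eke} uses them for
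Eilenberg--Mac\,Lane spaces. The use of a powerful subgroup with known
cohomology follows Symonds \cite{Sym}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cochains, transgression and powerful groups}

This section fixes notation and collects known results. We write
$\F = \F_p$. The symbol $\Lambda(x) \otimes \F[y]$ stands for the tensor
product of an exterior algebra on classes $x_i$ of degree one and a polynomial
algebra on classes $y_j$ of degree two.

\subsection{Cochains}

For a simplicial set $X$ let $C^s(X)$ be the space of all functions
$X_s \ra \F$. The complex $C^*(X)$ computes $H^*(X)$. We call a graded
subspace of $C^*(X)$ {\em cosimplicial} if it is closed under composition with
the face and degeneracy maps.

\begin{lemma} \label{operations}
Let $F \subseteq F'$ be cosimplicial subspaces of $C^*(X)$.
\begin{items}
\item[\rm (a)]
If all pointwise products of two elements of $F$ lie in $F'$, then so do all
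cup products of two elements of $F$.
\item[\rm (b)]
If all pointwise products of $p$ elements of $F$ lie in $F'$, then each of the
operations $Sq^i$, respectively $P^i$ and $\beta$, maps classes represented in
$F$ to classes represented in $F'$.
\end{items}
\end{lemma}

\begin{proof}
Part (a) follows from the Alexander--Whitney formula. The operations in (b)
are computed on a cocycle $f$ by evaluating $f^{\otimes p}$ on a natural
equivariant diagonal approximation \cite[\S\S 7, 8]{May}. By naturality the
result is a linear combination of products
$(f \circ \alpha_1) \cdots (f \circ \alpha_p)$, where the $\alpha_i$ are
simplicial operators.
\end{proof}

\subsection{Transgression}

Our groups are finite, profinite, or ascending unions of open profinite
subgroups, and all cochains on groups are locally constant. Let $EG$ be the
simplicial set with $EG_s = G^{s+1}$ and the diagonal action of $G$. By an
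$m$-cochain of $G$ with values in a module $V$ we mean a $G$-equivariant
function $EG_m \ra V$ which vanishes on degenerate simplices.

Let $N$ be an open normal subgroup of $G$ with finite quotient $P$, let $V$ be
a $P$-module, and let $m \geq 1$. A class $\theta \in H^m(N,V)$
{\em transgresses} to $\eta \in H^{m+1}(P,V)$ if there is an $m$-cochain $u$
of $G$ whose restriction to $N$ represents $\theta$ and whose coboundary is
the inflation of a cocycle representing $\eta$. This cocycle can be
prescribed, by adding an inflated cochain to $u$.

A class $\theta$ transgresses to some class if and only if it is $G$-invariant
and is killed by the differentials $d_2, \ldots, d_m$ of the
Lyndon--Hochschild--Serre (LHS) spectral sequence \cite{HS}. If $N = V$, then
the identity in $H^1(N,V)$ transgresses to the class of the extension, up to
sign.

\subsection{Powerful groups}

A finite $p$-group $H$ is {\em powerful} if $[H,H] \leq H^p$ for odd $p$, or
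$[H,H] \leq H^4$ for $p=2$. Put $H_j = H^{p^j}$. We use the following facts.
\begin{items}
\item[(P1)]
$H_j$ is powerful and consists of the $p^j$-th powers of the elements of $H$.
Further, $H_{j+1} = \Phi(H_j)$ and $[H_i,H_j] \leq H_{i+j}$, and the indices
$|H_j:H_{j+1}|$ do not increase with $j$ \cite[1.16, 2.4, 2.7]{DDMS}.
\item[(P2)]
A $p$-group of rank at most $r$ has a powerful characteristic subgroup of
index at most $p^{r(\ell-1)}$, where $\ell = \lceil \log_2 r \rceil + 2$
\cite[2.13]{DDMS}.
\item[(P3)]
$H$ has exactly $|H:H_i|$ elements of order dividing $p^i$. If $x,y \in H$
have orders dividing $p^{2i}$, then $x^{p^i}$ and $y^{p^i}$ commute \cite{FA}.
\end{items}

The next lemma is essentially contained in \cite{BP,MS,Wei}. We include a
proof of the form that we need.

\begin{lemma} \label{powerful}
Let $N$ be a powerful $p$-group and let $x_1, \ldots, x_d$ be a basis of
$H^1(N)$. In {\rm (b)} and {\rm (c)} assume that $N/N^4 \cong (\Z/4)^d$ if
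$p = 2$.
\begin{items}
\item[\rm (a)]
The Poincar\'e series of $H^*(N)$ is bounded coefficientwise by $(1-t)^{-d}$.
\item[\rm (b)]
The products $x_ix_j$ with $i<j$ are linearly independent. If
$y_1, \ldots, y_d \in H^2(N)$ are linearly independent modulo these products,
then $H^*(N) = \Lambda(x) \otimes \F[y]$.
\item[\rm (c)]
Let $N = \tilde{N}/Z$, where $\tilde{N}$ is powerful and
$Z \leq \Phi(\tilde{N})$ is central and elementary abelian of rank $d$. Then
the coordinates $y_1, \ldots, y_d$ of the extension class in $H^2(N,Z)$
satisfy the condition in {\rm (b)}.
\end{items}
\end{lemma}

\begin{proof}
Filter $\F N$ by the powers of its augmentation ideal. The associated graded
algebra is the restricted enveloping algebra of a graded restricted Lie
algebra generated in degree one \cite{Q68}. This Lie algebra is abelian, since
$[N,N]$ lies in the third dimension subgroup. So the graded algebra has the
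form $\F[X_1, \ldots, X_d]/(X_i^{p^{e_i}})$ with all $e_i \geq 1$. Its
cohomology has Poincar\'e series $(1-t)^{-d}$, and it is the first term of a
multiplicative spectral sequence converging to $H^*(N)$. This proves (a).

In (b) we have $p^{e_i} > 2$ for all $i$. So the first term is an exterior
algebra on $d$ classes of degree one tensored with a polynomial algebra on $d$
classes of degree two. The classes of degree one survive, as
$\dim H^1(N) = d$. Hence no non-zero class of degree two is a boundary, and
the $x_ix_j$ are independent. If the $y_j$ exist, then
$\dim H^2(N) \geq \binom{d}{2} + d$. Thus the classes of degree two survive as
well, and the spectral sequence collapses. It follows that $H^*(N)$ is
generated by the $x_i$ and $y_j$ and has Poincar\'e series $(1-t)^{-d}$. Also
$x_i^2 = 0$; for $p=2$ this holds because $x_i$ lifts to $\Z/4$. This proves
(b).

In (c) the inflation $H^1(N) \ra H^1(\tilde{N})$ is bijective, so the $y_j$
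are independent by the five-term sequence. They inflate to zero on
$\tilde{N}$, while the $x_ix_j$ remain independent there by (b).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Polynomial cochains}
\label{poly}

In this section and the next we fix $d \geq 1$ and a power $q$ of $p$ with
$q > 2d$.

For an abelian group $V$ let $J$ denote the augmentation ideal of $\F[V]$. A
function $V \ra \F$ has {\em degree at most $D$} if its linear extension
vanishes on $J^{D+1}$, that is, if all its $(D+1)$-fold differences vanish.
Such bounds are preserved by translations, and they add under pointwise
multiplication.

Let $K(V,m)$ be the simplicial abelian group whose $s$-simplices are the
normalised $m$-cocycles on the simplex $\Delta^s$ with values in $V$. Thus
$K(V,1)_s \cong V^s$. We define the augmented simplicial algebra
\[ R_D(V) = \F[K(V,1)]/J^{D+1}, \]
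where the quotient is formed in each simplicial degree. Since
$g^q - 1 = (g-1)^q$ in a group algebra over $\F$, we have
\begin{equation} \label{eq:period}
R_D(V) = R_D(V/qV) \quad \mbox{ for } D < q.
\end{equation}
A {\em weak equivalence} of simplicial vector spaces is a map which induces an
isomorphism on homology.

\begin{lemma} \label{lattice}
Let $L$ be free abelian of rank $e \leq D$. Then $\F[K(L,1)] \ra R_D(L)$ is a
weak equivalence.
\end{lemma}

\begin{proof}
Put $\ol{L} = L/pL$. In simplicial degree $s$ the quotient $J^j/J^{j+1}$ is
the part of degree $j$ of $\Sym(\ol{L})^{\otimes s}$. So $J^j/J^{j+1}$ is the
part of internal degree $j$ of the bar construction of the polynomial algebra
$\Sym(\ol{L})$. Its homology is $\Lambda^j \ol{L}$, concentrated in degree
$j$. Hence $H_s(R_D(L))$ has dimension at most $\binom{e}{s}$.

On the other hand, $H^s(L)$ has dimension $\binom{e}{s}$ and is spanned by cup
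products of $s$ homomorphisms $L \ra \F$. For $s \leq e$ these are functions
of degree at most $D$ on $L^s$. So the dual of the map in question is
surjective on cohomology, and therefore bijective.
\end{proof}

We now deloop this statement. For an augmented commutative simplicial algebra
$R$, Eilenberg and Mac\,Lane define a simplicial vector space $\ol{W}R$ with
\[ (\ol{W}R)_s = R_{s-1} \otimes \cdots \otimes R_0. \]
It is functorial in $R$ and naturally quasi-isomorphic to the bar construction
on the normalised chain algebra of $R$; see \cite[\S\S 17--20]{EM} and
\cite{Moo}. So $\ol{W}$ preserves weak equivalences. Moreover
$\ol{W}\F[K(V,1)] = \F[K(V,2)]$, by means of an isomorphism of groups
$K(V,2)_s \cong V^{s-1} \times \cdots \times V^0$ which is natural in $V$.

Let $B$ and $A$ be free $\Z/q$-modules of rank at most $d$, and put
\[ K = K(B,1) \times K(A,2), \quad \mbox{ so that } \quad
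   K_s \cong B^s \times A^{s-1} \times \cdots \times A^0. \]
Let $I_D$ be the kernel of the surjection
$\F[K] \ra R_D(B) \otimes \ol{W}R_D(A)$. This surjection is simplicial, and it
is a ring homomorphism in each degree. So $I_D$ is a simplicial ideal of
$\F[K]$. It is invariant under the automorphisms of $B$ and $A$.

Let $F_D(K) \subseteq C^*(K)$ be the cosimplicial subspace of functions
vanishing on $I_D$. A function on $K_s$ lies in $F_D(K)$ if and only if it has
degree at most $D$ in each of the factors $B^s, A^{s-1}, \ldots, A^0$
separately. Hence
\begin{equation} \label{eq:mult}
F_D(K) \cdot F_{D'}(K) \subseteq F_{D+D'}(K).
\end{equation}

Choose bases of $B$ and $A$. Let $x_i \in H^1(K)$ and $y_j \in H^2(K)$ be the
reductions modulo $p$ of the coordinates of the two fundamental classes.

\begin{theorem} \label{fibre}
Let $d \leq D < q$. Then $H^*(F_D(K)) \ra H^*(K)$ is injective. Its image is
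the subalgebra generated by the $x_i$ and $y_j$, and this subalgebra is
$\Lambda(x) \otimes \F[y]$.
\end{theorem}

\begin{proof}
Write $B = L/qL$ and $A = L'/qL'$ with $L$ and $L'$ free abelian, and put
$K' = K(L,1) \times K(L',2)$. By (\ref{eq:period}) and Lemma \ref{lattice},
the maps $\F[K(L,1)] \ra R_D(B)$ and $\F[K(L',1)] \ra R_D(A)$ are weak
equivalences. Apply $\ol{W}$ to the second one and use the Eilenberg--Zilber
theorem. It follows that $\F[K'] \ra \F[K]/I_D$ is a weak equivalence. So the
composite
\[ H^*(F_D(K)) \ra H^*(K) \ra H^*(K') = \Lambda(x) \otimes \F[y] \]
is bijective. In particular the first map is injective, and its image is the
same for all $D$ with $d \leq D < q$. Since $2d < q$, this image is closed
under products by (\ref{eq:mult}) and Lemma \ref{operations}. It contains the
$x_i$ and $y_j$, which are represented by linear functions, and it maps
isomorphically onto $H^*(K')$.
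\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A comparison theorem}
\label{compare}

{\it Definition:}
A {\em type} is a tuple $\tau = (P,B,\rho,A,\eta)$. Here $P$ is a finite
group, $B$ and $A$ are $P$-modules which are free of rank at most $d$ over
$\Z/q$, and $\rho \in H^2(P,B)$ and $\eta \in H^3(P,A)$.

Let $G$ be a group with an open normal subgroup $N$ and $G/N = P$. We say that
$G$ {\em has type} $\tau$ if there are classes $\xi \in H^1(N,B)$ and
$\theta \in H^2(N,A)$ such that
\begin{items}
\item[(T1)] $\xi$ transgresses to $\rho$ and $\theta$ transgresses to $\eta$;
\item[(T2)] $H^*(N) = \Lambda(x) \otimes \F[y]$, where the $x_i$ and $y_j$ are
the reductions modulo $p$ of the coordinates of $\xi$ and $\theta$.
\end{items}
\medskip

The definition is modelled on the construction of coclass families in
\cite{ELG,EG}, which starts from a lattice and two classes $\rho$ and $\eta$
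of these degrees. There $N$ is a quotient of the lattice. Here $N$ need not be
abelian, and its structure enters only through (T2).

\begin{theorem} \label{types}
For each type $\tau$ there is a graded algebra $\cH(\tau)$ over $H^*(P)$ such
that $H^*(G) \cong \cH(\tau)$ as algebras over $H^*(P)$ for every group $G$ of
type $\tau$. If $q > pd$, then $\cH(\tau)$ carries Steenrod operations, and
these isomorphisms commute with them.
\end{theorem}

\begin{proof}
We first construct $\cH(\tau)$. Choose cocycles representing $\rho$ and $\eta$
and denote them by the same letters. View $\sigma \in EP_s$ as a map
$\Delta^s \ra EP$. Let $Y$ be the simplicial set whose $s$-simplices are the
triples $(\sigma, v, u)$, where $\sigma \in EP_s$, and $v$ and $u$ are
normalised cochains on $\Delta^s$ of degrees $1$ and $2$, with values in $B$
and $A$, such that
\[ \delta v = \sigma^*\rho \quad \mbox{ and } \quad \delta u = \sigma^*\eta. \]
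The group $P$ acts freely on $Y$ by $g(\sigma,v,u) = (g\sigma, gv, gu)$. The
simplicial group $K$ of Section \ref{poly} acts on $Y$ by translating $(v,u)$,
and $K_s$ acts simply transitively on each fibre of $Y_s \ra EP_s$. The fibre
of $Y \ra EP$ over the vertex $1$ is $K$ itself.

Let $F_D(Y) \subseteq C^*(Y)$ consist of the functions which are annihilated
by $I_D$ under the translation action. As $I_D$ is a $P$-invariant simplicial
ideal, $F_D(Y)$ is a $P$-invariant cosimplicial subspace. The analogue of
(\ref{eq:mult}) holds, because it can be checked on each fibre. In degree $s$
the space $F_D(Y)$ is a direct sum indexed by the free $P$-set $EP_s$. So
$F_D(Y)$ is a complex of free $\F P$-modules.

Since $EP$ is contractible, $\rho$ and $\eta$ are coboundaries of normalised
cochains on $EP$ which need not be equivariant. Subtracting these cochains
gives an isomorphism $Y \cong EP \times K$ compatible with the action of $K$.
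It identifies $F_D(Y)$ with the degreewise tensor product of $C^*(EP)$ and
$F_D(K)$. Hence restriction to the fibre over $1$ is a quasi-isomorphism
\begin{equation} \label{eq:restrict}
F_D(Y) \ra F_D(K).
\end{equation}

Free $\F P$-modules are injective. So a quasi-isomorphism between complexes of
free $\F P$-modules in non-negative degrees is a homotopy equivalence over
$\F P$, and it remains a quasi-isomorphism on $P$-invariants. By
(\ref{eq:restrict}) and Theorem \ref{fibre} this applies to the inclusion
$F_d(Y) \subseteq F_D(Y)$ for $d \leq D < q$. Therefore the image
\[ \cH(\tau) \;=\; \mathrm{Im}\big( H^*(F_D(Y)^P) \ra H^*(Y/P) \big) \]
is the same for all such $D$. It contains the image of $H^*(P)$. By Lemma
\ref{operations} with $D = 2d$, it is a subalgebra of $H^*(Y/P)$. If $q > pd$,
then the same lemma with $D = pd$ shows that it is closed under the Steenrod
operations.

Now let $G$ have type $\tau$. By (T1) there are cochains $v$ and $u$ of $G$
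which restrict to representatives of $\xi$ and $\theta$ and whose coboundaries
are the inflations of $\rho$ and $\eta$. They are $N$-invariant, so they define
a $P$-equivariant simplicial map
\[ f : EG/N \ra Y : \sigma \mapsto (\ol{\sigma}, \sigma^*v, \sigma^*u), \]
where $\ol{\sigma}$ is the image of $\sigma$ in $EP$. The map $f$ is locally
constant, and it sends $EN/N$ into the fibre $K$. We obtain a commutative
square of complexes
\[ \begin{array}{ccc}
F_d(Y) & \stackrel{f^*}{\longrightarrow} & C^*(EG/N) \\
\downarrow & & \downarrow \\
F_d(K) & \longrightarrow & C^*(EN/N).
\end{array} \]
The left hand map is a quasi-isomorphism by (\ref{eq:restrict}), the right
hand map by Shapiro's lemma, and the lower map by Theorem \ref{fibre} and
(T2). So $f^*$ is a quasi-isomorphism. Both of its terms are complexes of free
$\F P$-modules. Taking invariants, we find that the composite
\[ H^*(F_d(Y)^P) \ra H^*(Y/P) \ra H^*(G) \]
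is bijective. The second map is induced by a simplicial map over $EP/P$. So it
is a homomorphism of algebras over $H^*(P)$ which commutes with the Steenrod
operations, and it restricts to the required isomorphism
$\cH(\tau) \ra H^*(G)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Congruence quotients}
\label{congruence}

We show that almost all congruence quotients of $\Gamma$ have the same type,
and we exhibit an infinite group of this type.

\subsection{Congruence filtrations}
\label{filtrations}

{\it Definition:}
Let $\Gamma$ be a profinite group acting continuously on a $\Z_p$-lattice $\g$
of rank $d \geq 1$. A {\em congruence filtration} with lattice $\g$ is a chain
$\Gamma_1 \geq \Gamma_2 \geq \ldots$ of open normal subgroups with trivial
intersection such that
\begin{items}
\item[(C1)] $[\Gamma_i,\Gamma_j] \leq \Gamma_{i+j}$ for all $i,j$;
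\item[(C2)] $\Gamma_{j+1} = \{ x^p \mid x \in \Gamma_j \}$, except possibly
for $p=2$ and $j=1$;
\item[(C3)] $\Gamma_j/\Gamma_{j+i} \cong \g/p^i\g$ as $\Gamma$-modules for
$1 \leq i \leq j$.
\end{items}
\medskip

For $\Gamma = \GL_n(\Z_p)$ these conditions hold with $\g = M_n(\Z_p)$ and
$\Gamma_j = 1 + p^j\g$. They also hold for the principal congruence subgroups
of $\mathrm{SL}_n(\Z_p)$. If $\Gamma$ is any compact $p$-adic analytic group
of dimension $d \geq 1$, then it has an open normal uniform subgroup
$U = \exp(\g)$. The subgroups $\Gamma_j = U^{p^{j-1}} = \exp(p^{j-1}\g)$ form
a congruence filtration; the isomorphism in (C3) is induced by
$p^{1-j}\log$. See \cite[Chapters 4, 8 and 9]{DDMS}.

For the rest of this section let $q = p^c > 2d$. Note that $c \geq 2$ if
$p=2$. Put
\[ P = \Gamma/\Gamma_c \quad \mbox{ and } \quad
   B = \Gamma_c/\Gamma_{2c} \cong \g/q\g. \]
By (C1), $B$ is a $P$-module. In the extension $\Gamma/\Gamma_{2c}$ the
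identity of $B$ transgresses to a class $\rho \in H^2(P,B)$. We consider the
type
\[ \tau = (P,B,\rho,B,0). \]

\subsection{The finite quotients}

\begin{lemma} \label{finite}
For $k \geq 2c$ the group $\Gamma/\Gamma_k$ has type $\tau$.
\end{lemma}

\begin{proof}
Let $G = \Gamma/\Gamma_k$ and $N = \Gamma_c/\Gamma_k$. Let $\xi : N \ra B$ be
the quotient map. It transgresses to $\rho$, as we may inflate a suitable
cochain from $\Gamma/\Gamma_{2c}$. The group $\Gamma/\Gamma_{k+c}$ is an
extension of $G$ by $\Gamma_k/\Gamma_{k+c} \cong B$. Let $\theta$ be the
restriction to $N$ of its class in $H^2(G,B)$. Then $\theta$ transgresses to
$0$. This gives (T1).

By (C1)--(C3) the group $\tilde{N} = \Gamma_c/\Gamma_{k+1}$ is powerful with
Frattini quotient $B/pB$. Its subgroup $Z = \Gamma_k/\Gamma_{k+1}$ is central
and elementary abelian of rank $d$, and it lies in $\Phi(\tilde{N})$. If
$p=2$, then $N/N^4 \cong (\Z/4)^d$. The reduction of $\theta$ modulo $p$ is
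the class of the extension $\tilde{N}$ of $N$. So (T2) holds by Lemma
\ref{powerful}.
\end{proof}

The classes $y_j$ in this proof inflate to zero on $\tilde{N}$. Passing to the
direct limit over $k$, we recover Lazard's formula
$H^*(\Gamma_c) = \Lambda(x)$. In particular $\Gamma_c$ has cohomological
dimension $d$, and $\Gamma$ has finite cohomology groups for all finite
$\F\Gamma$-modules.

\subsection{The limit group}

Let $\T = \g \otimes \Q_p/\Z_p$ with the discrete topology, and let
$S = \bigoplus_b S^b$ be the symmetric algebra on $(\g/p\g)^*$. Then
$H^*(\T) = S$, with $S^b$ in degree $2b$. For each open subgroup $\Delta$ of
$\Gamma$ there is a multiplicative spectral sequence
\begin{equation} \label{eq:ss}
E_2^{a,2b} = H^a(\Delta, S^b) \;\Longrightarrow\;
H^{a+2b}(\T \rtimes \Delta),
\end{equation}
whose odd rows vanish. To see this, note that $\T \rtimes \Delta$ is the union
of the open profinite subgroups $\T[p^j] \rtimes \Delta$. Their LHS spectral
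sequences consist of finite groups, so we may take the inverse limit over $j$.
The inverse system $H^*(\T[p^j])$ is pro-isomorphic to the constant system
$S$, and this identifies the $E_2$-term.

\begin{lemma} \label{limit}
The group $\T \rtimes \Gamma$ has type $\tau$.
\end{lemma}

\begin{proof}
Let $G = \T \rtimes \Gamma$ and $N = \T \rtimes \Gamma_c$. The quotient map
$\xi : N \ra B$ transgresses to $\rho$ as before. The homomorphism
$G \ra G : (t,\gamma) \mapsto (qt,\gamma)$ is surjective with kernel
$\T[q] \cong B$, and it has a continuous section. So it defines a class in
$H^2(G,B)$. The restriction $\theta$ of this class to $N$ transgresses to $0$.

The classes $y_j$ obtained from $\theta$ restrict to a basis of $H^2(\T)$. The
group $\Gamma_c$ acts trivially on $S$. Hence (\ref{eq:ss}) for
$\Delta = \Gamma_c$ has $E_2 = \Lambda(x) \otimes \F[y]$, and all its
generators survive. This gives (T2).
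\end{proof}

\subsection{The stable cohomology ring}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (a) follows from Lemmas \ref{finite} and \ref{limit} and Theorem
\ref{types}.

In (b) the group $\Gamma$ has $p$-cohomological dimension $d$ by Serre's
theorem \cite{Ser}. So (\ref{eq:ss}) for $\Delta = \Gamma$ is concentrated in
the columns $0 \leq a \leq d$. The $(p-1)$-st roots of unity
$\lambda \in \Z_p$ act on $\T \rtimes \Gamma$ by
$(t,\gamma) \mapsto (\lambda t,\gamma)$, and $\lambda$ acts on $E_2^{a,2b}$ as
$\lambda^b$. A non-zero differential must therefore lower $b$ by a positive
multiple of $p-1$. It would raise $a$ by at least $2p-1 > d$. So the spectral
sequence collapses.

In a given total degree, the values of $b$ that occur differ by at most
$d/2 < p-1$. So the terms $E_2^{a,2b}$ of this degree afford distinct
characters. Each of them is thus identified with an eigenspace $H^{a,b}$ in
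$H^{a+2b}(\T \rtimes \Gamma)$, which lies in filtration $a$. The product of
$H^{a,b}$ and $H^{a',b'}$ lies in filtration $a+a'$ and affords the character
$\lambda^{b+b'}$. It vanishes if $a+a' > d$, and otherwise it lies in
$H^{a+a',b+b'}$. Hence $H^*(\T \rtimes \Gamma)$ is isomorphic to
$E_2 = H^*(\Gamma,S)$ as a graded ring, and (b) follows from (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gl}]
Apply Theorem \ref{thm:main} to $\Gamma = \GL_n(\Z_p)$ with $d = n^2$. If
$p > 2n^2$, then $c=1$ and $d < 2p-2$. In this case $\Gamma$ has no element of
order $p$, because $n < p-1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite $p$-groups of bounded rank}
\label{rank}

Let $r$, $\ell$ and $q = p^c$ be as in Theorem \ref{thm:rank}, so that
$2 \leq c \leq \ell$. We use types with the rank bound $r$. Let $G$ be a
finite $p$-group of rank at most $r$. There is now no larger group to supply
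the class $\theta$, and our main task is to construct it.

\subsection{A characteristic series}

Choose a powerful characteristic subgroup $H$ of $G$ as in (P2). The
dimensions $d_j$ of the quotients $H_j/H_{j+1}$ are at most $r$ and do not
increase. So they cannot drop on each of $r+1$ consecutive intervals of length
$5c$. Hence there is an integer $a$ with $2c \leq a \leq 2c+5cr$ such that
\[ d_a = d_{a+1} = \ldots = d_{a+5c} =: d. \]
We put $M_j = H_{a+j}$ and $N = M_{3c}$. Then $N^q = M_{4c}$, and
\begin{equation} \label{eq:index}
\log_p |G:N^q| \;\leq\; r(\ell-1) + r(6c+5cr) \;\leq\; 6\ell r(r+1).
\end{equation}
If $d=0$, then $N=1$ and $G$ has type $(G,0,0,0,0)$. From now on we assume
$d \geq 1$. For $0 \leq j \leq 4c$ the group $M_j/M_{j+c}$ is abelian by (P1).
It has $d$ generators, exponent dividing $q$ and order $q^d$, so it is
isomorphic to $(\Z/q)^d$.

\begin{lemma} \label{omega}
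The set $A = \{ x \in M_0 \mid x^q = 1 \}$ is a central subgroup of $M_0$. It
is isomorphic to $(\Z/q)^d$ and contained in $M_{4c}$.
\end{lemma}

\begin{proof}
Each element of $A$ is the $q$-th power of an element of $H$ of order dividing
$q^2$. So the elements of $A$ commute by (P3), and $A$ is an abelian normal
subgroup of $G$. Applying (P3) to $M_0$, we see that $A$ has order $q^d$ and
has $p^d$ elements of order dividing $p$. Thus $A \cong (\Z/q)^d$. The group
$M_{4c}$ also has $q^d$ elements of order dividing $q$, so it contains $A$.

A $p$-element of $\GL_d(\F)$ has order dividing $q$, as $d < q$. The kernel of
$\GL_d(\Z/q) \ra \GL_d(\F)$ has exponent dividing $q$. So all $q^2$-th powers
in $G$ centralise $A$. These include the elements of $M_0$, since $a \geq 2c$.
\end{proof}

\subsection{A transgressive class}

Let $Z = A^{q/p}$ and let $z_1, \ldots, z_d$ be a basis of $H^1(Z)$.

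\begin{lemma} \label{modp}
There are classes $y_1, \ldots, y_d \in H^2(M_1)$ which restrict to
$\beta z_1, \ldots, \beta z_d$ on $Z$. For $1 \leq j \leq 3c$ we have
$H^*(M_j) = \Lambda(x) \otimes \F[y]$, where the $x_i$ form a basis of
$H^1(M_j)$. The restriction $H^3(M_j) \ra H^3(M_{j+1})$ is zero.
\end{lemma}

\begin{proof}
By Lemma \ref{powerful}(c), the ring $H^*(M_0/Z)$ is generated in degrees one
and two. So $H^3(M_0/Z)$ lies in the ideal generated by $H^1(M_0/Z)$, and it
restricts to zero on the Frattini subgroup $M_1/Z$.

In the central extension $M_0$ of $M_0/Z$ the class $z_i$ is transgressive. So
is $\beta z_i$, and its transgression lies in $H^3(M_0/Z)$. Hence $\beta z_i$
transgresses to zero in the extension $M_1$ of $M_1/Z$. Thus it is the
restriction of a class $y_i \in H^2(M_1)$.

For $1 \leq j \leq 3c$ we have $Z \leq \Phi(M_j)$, so all products of classes
in $H^1(M_j)$ vanish on $Z$. The $y_i$ are therefore independent modulo
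products, and Lemma \ref{powerful}(b) applies. The last assertion follows as
in the first paragraph.
\end{proof}

Let $1 \leq j \leq 3c$, and let $V$ be a finite abelian group with $qV=0$ and
trivial action. A class $\theta \in H^2(M_j,V)$ defines a central extension of
$M_j$ by $V$. The preimage of $A$ in this extension is abelian. Indeed, $A$ is
central in $M_j$ and consists of $q$-th powers of elements of $M_j$, and the
commutator pairing $M_j \times A \ra V$ is bimultiplicative. So raising
preimages to the $q$-th power gives a homomorphism $\phi(\theta) : A \ra V$.
The resulting map
\[ \phi : H^2(M_j,V) \ra \Hom(A,V) \]
is additive and natural in $V$. It is compatible with restriction and with the
action of $G$.

For $V = \F$ the map $\phi$ vanishes on products. Up to sign it sends $y_i$ to
$g \mapsto z_i(g^{q/p})$, and these homomorphisms form a basis of
$\Hom(A,\F)$. By Lemma \ref{modp} the kernel of $\phi$ on $H^2(M_j)$ is thus
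spanned by products, and it restricts to zero on $M_{j+1}$.

\begin{lemma} \label{phi}
The map $\phi : H^2(M_c,A) \ra \Hom(A,A)$ is surjective, and its kernel
restricts to zero on $M_{2c}$.
\end{lemma}

\begin{proof}
The obstruction to lifting a class in $H^2(M_j,\Z/p^j)$ to coefficients
$\Z/p^{j+1}$ lies in $H^3(M_j)$. By Lemma \ref{modp} it vanishes on $M_{j+1}$.
By induction the $y_i$ lift to $H^2(M_c,\Z/q)$. The images of these lifts
under $\phi$ reduce to a basis of $\Hom(A,\F)$, so they generate
$\Hom(A,\Z/q)$. As $A \cong (\Z/q)^d$, surjectivity follows.

For the kernel we prove the following claim by induction on $i \leq c$: if
$p^iV = 0$ and $\theta \in H^2(M_c,V)$ has $\phi(\theta) = 0$, then $\theta$
restricts to zero on $M_{c+i}$. The case $i=0$ is trivial. For $i \geq 1$ the
image of $\theta$ with coefficients $V/V[p]$ vanishes on $M_{c+i-1}$ by
induction. So the restriction of $\theta$ to $M_{c+i-1}$ comes from a class
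$\theta'$ with coefficients $V[p]$. As $V[p] \ra V$ is injective, we have
$\phi(\theta') = 0$. Hence $\theta'$ vanishes on $M_{c+i}$ by the case
$V = \F$ above.
\end{proof}

\begin{theorem} \label{hastype}
Let $P = G/N$ and $B = N/N^q$, and let $\rho \in H^2(P,B)$ be the
transgression of the identity of $B$ in $G/N^q$. Then $G$ has type
$(P,B,\rho,A,\eta)$ for some $\eta \in H^3(P,A)$.
\end{theorem}

\begin{proof}
The quotient map $\xi : N \ra B$ transgresses to $\rho$. By Lemma \ref{phi}
there is a class $\theta_0 \in H^2(M_c,A)$ for which $\phi(\theta_0)$ is the
identity of $A$. For $g \in G$ we have $\phi(g\theta_0 - \theta_0) = 0$. So the
restriction $\theta_1$ of $\theta_0$ to $M_{2c}$ is $G$-invariant, again by
Lemma \ref{phi}. Let $\theta$ be its restriction to $N$.

Consider the natural map from the LHS spectral sequence for
$M_{2c} \unlhd G$ to that for $N \unlhd G$, with coefficients $A$. It is zero
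on the row containing $d_2\theta_1$, because every homomorphism
$M_{2c} \ra A$ vanishes on $N = M_{2c}^q$. Hence $d_2\theta = 0$, and $\theta$
transgresses to a class $\eta \in H^3(P,A)$. This is (T1).

The reductions modulo $p$ of the coordinates of $\theta$ are mapped by $\phi$
to a basis of $\Hom(A,\F)$. So they are independent modulo products, and (T2)
follows from Lemma \ref{powerful}(b).
\end{proof}

\subsection{The number of cohomology rings}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
(a) The type in Theorem \ref{hastype} is determined by
$(G/N^q, N/N^q, A, \eta)$. Now use (\ref{eq:index}), Lemma \ref{omega} and
Theorem \ref{types}.

(b) For the upper bound we count types. Put $s = \ell r$, so that $s \geq 2$.
Let $Q$ be a $p$-group of rank at most $r$. By (P2), Lemma \ref{powerful}(a)
and the LHS spectral sequence, the Poincar\'e series of $H^*(Q)$ is bounded by
$(1-t)^{-s}$. So $\dim H^i(Q) \leq s^i$.

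By (\ref{eq:index}) the group $P$ has order at most $p^{6s^2}$. It arises from
the trivial group by successive central extensions with kernel of order $p$,
and there are at most $p^{s^2}$ choices at each step. So there are at most
$p^{6s^4+1}$ possibilities for $P$. As $P$ has $r$ generators, there are at
most $(r+1)q^{r^3} \leq p^{s^3}$ possibilities for each of the modules $A$ and
$B$. These modules have at most $s$ composition factors, all trivial. So there
are at most $p^{s^3}$ classes $\rho$ and at most $p^{s^4}$ classes $\eta$.
Altogether there are at most $p^{7s^4+3s^3+1} \leq p^{9s^4}$ types.

For the lower bound we follow Higman's count \cite{Hig}. Let $e+f = r$ and
$E = (\Z/p)^e$. Let $W \leq H^2(E)$ be an $f$-dimensional subspace of the span
of the $x_ix_j$ with $i<j$. It defines a central extension $G$ of $E$ of order
$p^r$. Inflation identifies $H^1(E)$ with $H^1(G)$ and has kernel $W$ in
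degree two. So the ring $H^*(G)$ determines $W$ up to the action of
$\GL_e(\F)$. This gives at least $p^m$ rings, where
$m = f(\binom{e}{2} - f) - e^2$. For $f = \lfloor r/3 \rfloor$ we get
$m = \frac{2}{27}r^3 - O(r^2)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An example}
\label{example}

We use the Quillen category to show that the bound in Theorem \ref{thm:gl} has
to grow with $n$. We say that a subgroup of $\GL_n(\F)$ {\em lifts} to a ring
$R$ mapping onto $\F$ if it is the isomorphic image of a subgroup of
$\GL_n(R)$.

\subsection{Lifting elementary abelian subgroups}

\begin{lemma} \label{lifting}
Suppose that the rings $H^*(\GL_n(\Z/p^j))$ with $j \geq k$ are all isomorphic
as algebras over $H^*(\GL_n(\F))$. Then every elementary abelian $p$-subgroup
of $\GL_n(\F)$ which lifts to $\Z/p^k$ also lifts to $\Z_p$.
\end{lemma}

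\begin{proof}
Let $Q = \GL_n(\F)$ and let $\pi_j : \GL_n(\Z/p^j) \ra Q$ be reduction. For an
elementary abelian $p$-subgroup $E$ of $Q$ let $\mathfrak{p}_E$ be the prime
ideal of classes in $H^*(Q)$ with nilpotent restriction to $E$. Quillen
\cite{Q71} proved that $\mathfrak{p}_E \supseteq \mathfrak{p}_{E'}$ if and only
if $E$ is conjugate into $E'$. He also proved that a class is nilpotent if all
its restrictions to elementary abelian $p$-subgroups are. So the radical of
$\ker \pi_j^*$ is the intersection of the ideals $\mathfrak{p}_{\pi_j(E')}$,
where $E'$ runs over the elementary abelian $p$-subgroups of
$\GL_n(\Z/p^j)$. It follows that $E$ lifts to $\Z/p^j$ if and only if
$\mathfrak{p}_E \supseteq \ker \pi_j^*$.

By assumption $\ker \pi_j^*$ is the same for all $j \geq k$. So if $E$ lifts
to $\Z/p^k$, then its lifts to the rings $\Z/p^j$ form an inverse system of
non-empty finite sets. An element of the inverse limit is a lift to $\Z_p$.
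\end{proof}

Together with Theorem \ref{thm:gl} this gives a lifting criterion which does
not involve the order of the subgroup.

\begin{corollary}
Let $p^c > 2n^2$. An elementary abelian $p$-subgroup of $\GL_n(\F)$ lifts to
$\Z_p$ if and only if it lifts to $\Z/p^{2c}$.
\end{corollary}

\subsection{A subgroup which does not lift}

Let $p$ be odd, $k \geq 2$ and $n = p^k - 2$. Let $E$ be elementary abelian of
order $p^k$ and put $R = \Z/p^k$. The sum $\nu$ of the elements of $E$ lies in
the augmentation ideal $I$ of $RE$. The $RE$-module $W = I/R\nu$ is free of
rank $n$ over $R$. Put $\ol{W} = W/pW$.

Let $C \leq E$ have order $p$, and let $t_1, \ldots, t_m$ be a transversal of
$C$ in $E$, so that $m = p^{k-1}$. The elements
\[ t_1, \quad t_1 + \ldots + t_m, \quad t_3 - t_1, \quad \ldots, \quad
   t_m - t_1 \]
form a basis of $\F E$ over $\F C$. The first has augmentation $1$ and the
others have augmentation $0$. The element $\nu$ spans the socle of the summand
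generated by the second. Hence a generator of $C$ acts on $\ol{W}$ with two
Jordan blocks of size $p-1$ and $m-2$ blocks of size $p$. In particular $E$
acts faithfully on $\ol{W}$. So $E$ is a subgroup of $\GL_n(\F)$, and it lifts
to $\Z/p^k$.

Suppose that $E$ lifts to $\Z_p$, and let $\chi$ be the character of a lift.
Every $\Z_pC$-lattice is a direct sum of copies of $\Z_p$, $\Z_p[\zeta_p]$ and
$\Z_pC$ \cite[\S 34B]{CR}. These reduce to Jordan blocks of the distinct sizes
$1$, $p-1$ and $p$, and a generator of $C$ has traces $1$, $-1$ and $0$ on
them. So $\chi(g) = -2$ for all $g \neq 1$, while $\chi(1) = p^k-2$. Then the
trivial character has multiplicity $-1$ in $\chi$, which is impossible.

By Lemma \ref{lifting}, the rings $H^*(\GL_n(\Z/p^j))$ with
$j \geq k = \log_p(n+2)$ are therefore not all isomorphic as algebras over
$H^*(\GL_n(\F))$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
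\end{document}
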